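# Almost sure polynomial turbulence for the cubic Szegő equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic Szegő equation on the circle with Gaussian data of covariance $(1-\partial_x^2)^{-s}$. For every $\frac12<\sigma<s-\frac12$, we prove that almost surely $\sup_{0\le t\le T}\|u(t)\|_{H^\sigma}$ lies between two positive powers of $T$ for all large $T$. The same holds in Hölder norms for every $s>\frac12$. Thus the forward cascade has probability one, while the superpolynomial growth that is generic in the sense of Baire has probability zero. This answers a question of Coe and Tolomeo. We also bound the mean energy spectrum above and below by power laws on a growing range of frequencies.

## 1. Introduction

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb T)$ onto the space $L^2_+$ of functions with nonnegative frequencies. The cubic Szegő equation

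$$i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0,$$

was introduced by Gérard and Grellier [5]. It conserves the $H^{1/2}$ norm. It has a global flow $\Phi_t$ on $H^\sigma_+$ for $\sigma\ge\frac12$ [5], and on $BMO_+$ [10].

For $s>\frac12$, let $\mu=\mu_s$ be the law of

$$u_0=\sum_{n\ge0}\frac{\xi_n}{\langle n\rangle^{s}}\,\mathrm e^{inx},$$

where the $\xi_n$ are independent standard complex Gaussians. Almost surely $u_0\notin H^{s-1/2}$, and $u_0$ belongs to the Hölder–Zygmund space $C^\gamma$ for every $\gamma<s-\frac12$.

### Previous results

Bourgain [2] asked whether, and how fast, Sobolev norms can grow for Hamiltonian equations on compact domains. Unbounded orbits are now known in several settings, including the cubic Schrödinger equation on $\mathbb R\times\mathbb T^2$ [12]. Recent preprints of Chen construct them for the half-wave equation on $\mathbb T$ and the cubic Schrödinger equation on $\mathbb T^2$ [3]. These results concern specially constructed data.

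For the Szegő equation on the circle, the main known results are these.

* For $\sigma>1$, the $H^\sigma$ norm grows at most exponentially [5].
* Rational data have bounded orbits in every $H^\sigma$ [7]. So do data whose Hankel singular values decrease by a sufficiently small ratio at each step [9].
* For a dense $G_\delta$ set of smooth data, all norms above $H^{1/2}$ grow faster than any power of $t$ along one sequence of times and are bounded along another [8]. This gives no information about probability.
* Coe and Tolomeo [4], continuing the program of Tzvetkov [14], proved that $\mu_s$ is quasi-invariant for $s>1$. For $\frac12<s<1$, $s\ne\frac34$, they proved that it becomes singular at all but countably many times.

In [4, Remark 3.7], Coe and Tolomeo note that it is unclear whether turbulent solutions are typical. They ask for either good almost sure bounds on Sobolev norms or a set of turbulent solutions of positive probability. We prove both.

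### Results

Write $u(t)=\Phi_tu_0$.

**Theorem 1.** *Let $s>\frac12$. Let $\mathcal X=C^\gamma$ with $0<\gamma<s-\frac12$, or let $\mathcal X=H^\sigma$ with $\frac12<\sigma<s-\frac12$. There are deterministic constants $0<c<C$ such that, for $\mu_s$-almost every $u_0$,*

$$T^{c}\le\sup_{0\le t\le T}\|u(t)\|_{\mathcal X}\le T^{C}\qquad\text{for all }T\ge T_0(u_0).$$

By scaling and the Cameron–Martin theorem, the conclusion also holds for the data $u_*+\epsilon u_0$, for any fixed $u_*\in H^s_+$ and $\epsilon>0$. To my knowledge, this is the first proof of unbounded Sobolev growth with positive Gaussian probability for an autonomous nonlinear Hamiltonian PDE on a compact domain with a coercive conservation law.

The second theorem concerns the mean spectrum

$$\mathcal E(t,n)=\mathbb E\sum_{m\ge n}m\,|\hat u(t,m)|^2 .$$

For $s>1$, its initial value is comparable to $n^{2-2s}$.

**Theorem 2.**

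*(a) For $s>\frac12$ there is $\gamma_0>0$ such that $\sup_t\mathbb E\|u(t)\|_{C^{\gamma_0}}^2<\infty$.*

*(b) For $s>1$ there are $c,C>0$ such that $\mathcal E(t,n)\le Cn^{-c}$ for all $t$ and all $n\ge1$, and*

$$\mathcal E(t,n)\ge n^{-6\sqrt s-2}\qquad\text{whenever } C\le n\le |t|^{c}.$$

Part (b) exhibits two regimes.

* For $\sigma>\frac12$ close to $\frac12$, the mean $\mathbb E\|u(t)\|^2_{H^\sigma}$ is bounded. By Fatou's lemma and Theorem 1, almost surely $\liminf_{t\to\infty}\|u(t)\|_{H^\sigma}<\infty$ and $\limsup_{t\to\infty}\|u(t)\|_{H^\sigma}=\infty$.
* For $3\sqrt s+\frac32<\sigma<s-\frac12$, the same mean exceeds a positive power of $|t|$ at *every* large time. This range is nonempty for $s\ge13$.

We do not claim that any of the exponents are sharp.

### Method

The equation is integrable, with the singular values of two Hankel operators as actions. The proof has three steps.

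1. Rotating the angles of a fixed number of nearby singular values can create structure at very high frequency, whatever the other angles are. Extreme concentration, however, occurs only for a small set of angles (Section 4).
2. The singular values of a Gaussian Hankel operator are polynomially separated (Section 5).
3. Small Cameron–Martin shifts of the datum simulate rotations of the angles. This transfers the first step to the actual flow (Section 6).

The Lax pairs, the angles and the explicit formula behind Section 3 are due to Gérard and Grellier [5–8]. The formula for a single rotation is modelled on the Adamyan–Arov–Krein parametrization [1] and on Aleksandrov–Clark families. Lemma 4.2 uses the classical idea of Bianchi permutability of Darboux transformations.

## 2. Hankel operators

We write $z=\mathrm e^{ix}$ and $\langle f,g\rangle=\int f\bar g\,\frac{dx}{2\pi}$. Let $S$ be multiplication by $z$ on $L^2_+$. For dyadic $M\ge1$, let $\Delta_M$ be a smooth Littlewood–Paley projection to frequencies in $[M/2,2M]$. Fix

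$$0<\alpha<\min(1,s-\tfrac12),\qquad \beta=\frac{\alpha}{8s+8}.$$

Constants $c,C$ may depend on fixed parameters, but never on $N,n,t,\varepsilon$. The integer $N$ is taken large in Sections 5–8.

Define antilinear operators on $L^2_+$ by

$$H_uf=\Pi(u\bar f),\qquad K_u=H_uS=S^*H_u=H_{S^*u}.$$

We often drop the subscript, and $H^2$ always denotes the square of the operator. One has

$$\langle Hf,g\rangle=\langle u,fg\rangle=\langle Hg,f\rangle,\qquad K^2=S^*H^2S=H^2-\langle\cdot,u\rangle u.\tag{2.1}$$

For continuous $u$, the operator $H$ is compact. Let $\rho_1\ge\rho_2\ge\cdots$ be its singular values, with orthonormal vectors $e_j$ such that $He_j=\rho_je_j$. As a real-linear operator, $H$ is symmetric for $\operatorname{Re}\langle\cdot,\cdot\rangle$, with eigenpairs $(\rho_j,e_j)$ and $(-\rho_j,ie_j)$. By (2.1), the singular values of $H$ and $K$ interlace.

We measure the part of $u$ above frequency $n$ by the nonincreasing sequence

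$$\omega_n(u)=\|H_uS^n\|=\|S^{*n}H_u\|.$$

It satisfies $\rho_{n+1}\le\omega_n(u)$ and

$$\omega_n(u)^2\le\|H_uS^n\|_{HS}^2=\sum_{m\ge n}(m-n+1)|\hat u(m)|^2.\tag{2.2}$$

Nehari's theorem [13] says that $u=\Pi\psi$ for some $\psi$ with $\|\psi\|_\infty=\|H_u\|$. Hence

$$\|H_uf\|_p\le C_p\|H_u\|\|f\|_p\quad(2\le p<\infty),\qquad \|\Delta_Mu\|_\infty\le C\omega_n(u)\quad(M\ge2n).\tag{2.3}$$

Conversely, $\omega_n(u)$ is at most the uniform distance from $u$ to the polynomials of degree less than $n$. So for $\gamma>0$ the norm

$$[u]_\gamma=\sup_{n\ge0}(1+n)^\gamma\omega_n(u)$$

is equivalent to the norm of $C^\gamma_+$, and $\rho_j\le[u]_\gamma j^{-\gamma}$.

**Lemma 2.1.** *Let $n\ge1$.*

*(a) $\omega_n(u)\le\rho_{N+1}+n^{-1/2}\sum_{j\le N}\rho_j\|e_j\|_4^2$.*

*(b) Suppose that $\rho>0$ and that $H_ug-\rho g$ is a constant function. For $2\le p<\infty$ there is $c_p>0$ such that $\omega_n(u)\le c_p\rho$ implies $\|g\|_p\le2\sqrt n\|g\|_2$. If $R\ge\max([u]_\alpha,\rho)$, then $\|g\|_{C^{\alpha/2}}\le C(R/\rho)^C\|g\|_2$.*

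*Proof.* (a) For unit vectors $f,g$ and $0\le m<n$,

$$|\langle HS^nf,g\rangle|=|\langle HS^mf,S^{n-m}g\rangle|\le\rho_{N+1}+\sum_{j\le N}\rho_j\,|\widehat{e_j\bar f}(m)|\,|\widehat{e_j\bar g}(n-m)|.$$

Take the $\ell^2$ norm in $m$. The Hausdorff–Young inequality gives $\|\widehat{e_j\bar f}\|_{\ell^4}\le\|e_j\bar f\|_{4/3}\le\|e_j\|_4$, and (a) follows.

(b) For $m\ge1$ we have $\rho S^{*m}g=H_{S^{*m}u}g$. Thus

$$g=g_{<n}+\rho^{-1}S^nH_{S^{*n}u}\,g,$$

where $g_{<n}$ is the part of $g$ with frequencies below $n$. By (2.3), for small $c_p$ the last operator has norm at most $\frac12$ on both $L^2_+$ and $L^p_+$. The Neumann series gives $\|g\|_p\le2\|g_{<n}\|_p\le2\sqrt n\|g\|_2$.

Now take $p=2/\alpha$ and $n=\lceil(R/c_p\rho)^{1/\alpha}\rceil$. Then $\|S^{*m}g\|_p\le C(R/\rho)m^{-\alpha}\|g\|_p$, and Bernstein's inequality gives the Hölder bound. ∎

Call an index $j$ *regular* if $\delta:=\operatorname{dist}(\rho_j^2,\operatorname{spec}K^2)>0$. Fix such an index and write $\rho=\rho_j$, $e=e_j$.

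By interlacing, $\rho>0$ is a simple eigenvalue of the real-linear operator $H$, at distance at least $\delta/(2\rho_1)$ from the rest of its spectrum. In particular $e$ is unique up to sign. Since $(K^2-\rho^2)e=-\langle e,u\rangle u$ and $\|u\|_2\le\rho_1$,

$$|\langle e,u\rangle|\ge\delta/\rho_1 .\tag{2.4}$$

Also $\langle e,u\rangle=\rho\langle1,e\rangle$. The constant $\kappa=i\rho/\langle e,u\rangle$ therefore satisfies $\langle\kappa,e\rangle=i$, so it is real-orthogonal to $e$. Hence there is a unique $g=g_j$, real-orthogonal to $e$, with

$$Hg=\rho g+\kappa,\qquad\text{and}\qquad\|g\|_2\le2\rho_1^3\delta^{-2}.\tag{2.5}$$

**Lemma 2.2.** *Let $u\in C^\alpha_+$.*

*(a) $2\rho\operatorname{Im}(e\bar g)=1$ on $\mathbb T$. In particular, $e$ has no zero on $\mathbb T$ and $\|1/e\|_2\le4\rho_1^4\delta^{-2}$.*

*(b) For $y\in\{e,g\}$, put $B_yf=e\,\Pi(\bar yf)$. Then*

$$B_yS=SB_y+\langle S\,\cdot\,,y\rangle e,$$

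$$\rho H_{ey}=B_yH+HB_y-\langle Hy,\cdot\rangle e,\qquad \rho K_{ey}=B_yK+KB_y.$$

*The operator $B_e$ is selfadjoint. For $y=e$ these identities need only $He=\rho e$, and not the regularity of the index.*

*Proof.* (a) For $n\ge0$, (2.1) gives $\langle He,z^ng\rangle=\langle Hg,z^ne\rangle$. So the $n$th Fourier coefficient of $\rho(e\bar g-\bar eg)$ is $i\delta_{n0}$. This function is purely imaginary, hence equal to $i$.

(b) The first identity follows from $\Pi(z\psi)=z\Pi\psi+\langle z\psi,1\rangle$. Next, the decomposition $y\bar f=\Pi(y\bar f)+\overline{\Pi(\bar yf)}-\langle y,f\rangle$ gives

$$H_{ey}f=e\,\Pi(y\bar f)+\Pi\big(e\,\overline{\Pi(\bar yf)}\big)-\langle y,f\rangle e.$$

Write $Hy=\rho y+\kappa_y$ with $\kappa_y$ constant. Then

$$\rho\Pi(y\bar f)=\Pi(\bar yHf)-\langle\kappa_y,f\rangle,\qquad \rho\Pi(e\bar\psi)=H(e\psi)\quad(\psi\in L^2_+).$$

This proves the second identity. To get the third, compose the second with $S$, and use the first together with $\langle Hy,Sf\rangle=\rho\langle y,Sf\rangle$. ∎

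## 3. The angles

Let $v,w\in C^\infty_+$. Let $U=\phi(H_v^2)$ and $V=\chi(K_v^2)$, where $\phi,\chi$ are unimodular Borel functions. We call $w$ the *$(U,V)$-twist* of $v$ if there is a unitary operator $\mathcal U$ on $L^2_+$ with

$$w=\mathcal Uv,\qquad\mathcal U^*H_w\mathcal U=UH_v,\qquad\mathcal U^*K_w\mathcal U=VK_v.$$

Antilinearity gives $UH_v=H_vU^*$ and $VK_v=K_vV^*$. So twists preserve both sequences of singular values. Composing twists multiplies the functions $\phi$ and the functions $\chi$.

Put $\Sigma=VS^*U^*$. Then

$$\Sigma H_v=H_vSV^*U,\tag{3.1}$$

so the closed range $\mathcal R$ of $H_v$ is invariant under $\Sigma$. The identity $S^*H_w=K_w$ shows that $\mathcal U^*S^*\mathcal U=\Sigma$ on $\mathcal R$. The identity $H_w1=w$ shows that $\mathcal U^*1-U1\in\ker H_v=\mathcal R^\perp$. Therefore

$$\omega_n(w)=\|\Sigma^nH_v\|,\qquad\hat w(n)=\langle\Sigma^nv,U1\rangle.\tag{3.2}$$

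In particular, a twist is unique if it exists.

Now let $u\in L^2_+$ be continuous, let $W$ be a finite set of regular indices, and let $a\in\mathbb R^W$. Put $P_j=\langle\cdot,e_j\rangle e_j$ and $P_a=\sum_{j\in W}a_jP_j$. Define

$$\Omega_n(u;t,a)=\Big\|\big(\mathrm e^{itK_u^2}S^*\mathrm e^{-itH_u^2-iP_a}\big)^nH_u\Big\|.$$

This is continuous in $u$ for the uniform norm, uniformly in $a$. Telescoping the $n$th power and using (3.1) gives

$$|\Omega_n(u;t,a)-\Omega_n(u;t,a')|\le n\max_{j\in W}\rho_j|a_j-a_j'|.\tag{3.3}$$

If $\|H_u\|,\|H_{u'}\|\le R$, telescoping also gives

$$|\Omega_n(u;t,0)-\Omega_n(u';t,0)|\le(1+4n|t|R^2)\|u-u'\|_\infty.\tag{3.4}$$

**Lemma 3.1.** *For smooth $u$, $\Phi_tu$ is the $(\mathrm e^{itH_u^2},\mathrm e^{itK_u^2})$-twist of $u$. For every $u\in C^\alpha_+$, the $\rho_j$ are conserved and $\omega_n(\Phi_tu)=\Omega_n(u;t,0)$.*

*Proof.* Let $\mathcal Tf=\Pi(|u(t)|^2f)$. For smooth solutions, the Lax identities of [5, 6] read

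$$i\partial_tH=\mathcal TH+H\mathcal T-H^3,\qquad i\partial_tK=\mathcal TK+K\mathcal T-K^3.$$

Solve $i\partial_t\mathcal U=\mathcal T\mathcal U$ with $\mathcal U(0)=I$. Then $u(t)=\mathcal Uu(0)$, and $\tilde H=\mathcal U^*H\mathcal U$ solves $\partial_t\tilde H=i\tilde H^3$. So $\tilde H(t)=\mathrm e^{it\tilde H(0)^2}\tilde H(0)$, and likewise for $K$. With (3.2), this proves the lemma for smooth data.

For the general case, fix $p>\max(2,1/\alpha)$. If $u\in C^\alpha_+$, then $H_u$ lies in the Schatten class $\mathfrak S_p$. Consider any $u$ with $H_u\in\mathfrak S_p$. Its Fejér means $u_m$ satisfy $H_{u_m}\to H_u$ in $\mathfrak S_p$, because translations act isometrically and continuously.

The flow is continuous for the $L^2$ topology [10, 11]. Hence $H_{\Phi_tu_m}\to H_{\Phi_tu}$ weakly in $\mathfrak S_p$, and $\|H_{\Phi_tu}\|_{\mathfrak S_p}\le\|H_u\|_{\mathfrak S_p}$. Applying this inequality to $\Phi_tu$ and $-t$ gives equality. By uniform convexity of $\mathfrak S_p$, the convergence holds in norm, and we can pass to the limit. ∎

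## 4. Rotating finitely many angles

The following deterministic statement is the core of the proof.

**Proposition 4.1.** *Let $u\in C^\alpha_+$, $t\in\mathbb R$ and $n\ge1$.*

*(a) Suppose that $\operatorname{dist}(\rho_j^2,\operatorname{spec}K^2)\ge\delta>0$ for $j\le N$. If $a$ is uniform in $[0,\varepsilon]^N$ with $0<\varepsilon\le2\pi$, then*

$$\mathbb E_a\big(\Omega_n(u;t,a)-\rho_{N+1}\big)_+\le CN\rho_1^5\delta^{-2}(n\varepsilon)^{-1/2}.$$

*(b) For each $k\ge1$ there is $c_k>0$ with the following property. Suppose that $W=\{j,\dots,j+k\}$ consists of regular indices, and put*

$$\Lambda=\prod_{r\in W\setminus\{j\}}\frac{\rho_j+\rho_r}{|\rho_j-\rho_r|}.$$

*If $n<c_k\Lambda^{1/3}$, then $\max_{a\in\mathbb R^W}\Omega_n(u;t,a)\ge c_k\rho_{j+k}$.*

By continuity we may assume that $u$ is smooth. Put $v=\Phi_tu$. In this section the $e_l$ are the eigenvectors of $H_v$.

### One rotation

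Fix a regular index $r$ and write $e=e_r$, $\rho=\rho_r$. The holomorphic function $F=2\Pi(|e|^2)-1$ satisfies $F(0)=1$. By Lemma 2.2(a), $\operatorname{Re}F=|e|^2>0$ on $\mathbb T$. Hence

$$d_\theta=\cos\tfrac\theta2+iF\sin\tfrac\theta2$$

has no zero on the closed disc. Define

$$e_\theta=\frac e{d_\theta},\qquad v_\theta=v+\rho\Big(\frac{e_\theta}{\bar e_\theta}-\frac e{\bar e}\Big).$$

The holomorphic function $F_\theta=-2i\,\partial_\theta d_\theta/d_\theta$ equals $1$ at the origin. Its real part on $\mathbb T$ is $\operatorname{Re}F/|d_\theta|^2=|e_\theta|^2$. So $\|e_\theta\|_2=1$, $F_\theta=2\Pi(|e_\theta|^2)-1$, and

$$\partial_\theta e_\theta=-\tfrac i2F_\theta e_\theta=-iB_{e_\theta}e_\theta+\tfrac i2e_\theta,\qquad\partial_\theta(e_\theta/\bar e_\theta)=-ie_\theta^2,\tag{4.1}$$

where $B_{e_\theta}f=e_\theta\Pi(\bar e_\theta f)$. Thus $\partial_\theta v_\theta=-i\rho e_\theta^2$, and $v_\theta\in C^\infty_+$. Moreover,

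$$v_\theta\bar e_\theta-\rho e_\theta=(v\bar e-\rho e)/\bar d_\theta$$

has only negative frequencies. Therefore $H_{v_\theta}e_\theta=\rho e_\theta$.

Write $B=B_{e_\theta}$, and let $P^\theta$ be the orthogonal projection onto $\mathbb Ce_\theta$. By Lemma 2.2(b), along this curve

$$i\partial_\theta v_\theta=Bv_\theta,\qquad i\partial_\theta H=BH+HB-P^\theta H,\qquad i\partial_\theta K=BK+KB.$$

Solve $i\partial_\theta\mathcal U=B\mathcal U$ with $\mathcal U(0)=I$. Then $v_\theta=\mathcal Uv$, and $e_\theta=\mathrm e^{i\theta/2}\mathcal Ue$ by (4.1). The operator $\mathcal U^*K\mathcal U$ is constant, and $\tilde H=\mathcal U^*H\mathcal U$ solves $\partial_\theta\tilde H=iP_r\tilde H$. Hence $v_\theta$ is the $(\mathrm e^{i\theta P_r},I)$-twist of $v$. Its other eigenvectors are the $\mathcal Ue_l$.

At each point of $\mathbb T$, $|e_\theta|^{-2}=|d_\theta|^2/\operatorname{Re}F$ is a positive quadratic form of determinant one in $(\cos\frac\theta2,\sin\frac\theta2)$. If its eigenvalues are $\lambda^{\pm1}$, then the form and its inverse square both have mean $(\lambda+\lambda^{-1})/2$. So, pointwise on $\mathbb T$,

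$$\max_\theta|e_\theta|\cdot\min_\theta|e_\theta|=1,\qquad\int_0^{2\pi}|e_\theta|^4d\theta=\int_0^{2\pi}|e_\theta|^{-2}d\theta.\tag{4.2}$$

### Several rotations

Composing these rotations gives the $(\mathrm e^{iP_a},I)$-twist $v(a)$ of $v$, for $a\in\mathbb R^W$. By uniqueness of twists, it is independent of the order of composition and is $2\pi$-periodic in each $a_r$. By (3.2) and Lemma 3.1,

$$\omega_n(v(a))=\Omega_n(u;t,a).$$

For $l\in W$, the transported eigenvector $e_l(a)$ has its sign determined by

$$\langle e_l(a),v(a)\rangle=\mathrm e^{ia_l/2}\langle e_l,v\rangle\ne0.$$

So it too is independent of the order, and

$$\partial_{a_r}e_l=-ie_r\Pi(\bar e_re_l)+\tfrac i2\delta_{rl}e_l.\tag{4.3}$$

The family has two further properties.

**(i)** Adding $2\pi$ to $a_r$ changes the sign of $e_r$ and leaves the other $e_l$ unchanged.

**(ii)** For $l\ne r$, the function $\rho_le_l-\rho_r(e_r/\bar e_r)\bar e_l$ is independent of $a_r$.

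Property (i) follows from the sign rule. To prove (ii), put $y=\Pi(\bar e_re_l)$. Then $\rho_ly=\Pi(v(a)\bar e_r\bar e_l)=\rho_r\Pi(e_r\bar e_l)$. Since $e_r\perp e_l$, it follows that $\rho_re_r\bar e_l=\rho_ly+\rho_r\bar y$. By (4.1) and (4.3), the $a_r$-derivative of the function in (ii) is

$$ie_r(-\rho_ly+\rho_re_r\bar e_l-\rho_r\bar y)=0.$$

Because $\rho_l\ne\rho_r$, property (ii) expresses $e_l$ explicitly along each rotation. In particular, the $e_l$ are continuous in $a$ with values in $C^\infty$. By (4.3) they are $C^1$ in $a$.

**Lemma 4.2.** *Let $\rho_l$, $l\in W$, be distinct positive numbers. Let $E_l:\mathbb R^W\to\mathbb C\setminus\{0\}$ be continuous functions satisfying (i) and (ii). Then, for $j\in W$,*

$$\frac{\sup|E_j|}{\inf|E_j|}\ge\prod_{r\ne j}\frac{\rho_j+\rho_r}{|\rho_j-\rho_r|}.$$

*Proof.* We use induction on $|W|$, the case $|W|=1$ being trivial.

Let $J_l\zeta=\rho_l(E_l/\bar E_l)\bar\zeta$. This is $\rho_l$ times the reflection of $\mathbb C$ in the line $\mathbb RE_l$. For $l\ne r$, put $E_l^r=(\rho_l-J_r)E_l$. It is nonzero, and by (ii) it is independent of $a_r$. Define $J_l^r$ from $E^r_l$ as $J_l$ was defined from $E_l$. We claim that

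$$(\lambda-J_l^r)(\lambda-J_r)=(\lambda-J_r^l)(\lambda-J_l)\qquad(\lambda\in\mathbb R).\tag{4.4}$$

The difference of the two sides has the form $\zeta\mapsto\lambda\xi\bar\zeta+\xi'\zeta$. It annihilates $E_r$ at $\lambda=\rho_r$ and $E_l$ at $\lambda=\rho_l$. So $|\xi'|=\rho_r|\xi|=\rho_l|\xi|$, and $\xi=\xi'=0$.

Fix $r\ne j$. The family $(E_l^r)_{l\ne r}$, defined on $\mathbb R^{W\setminus\{r\}}$, satisfies (i). It also satisfies (ii): by (4.4), for distinct $l,m,r$,

$$(\rho_m-J_l^r)E_m^r=(\rho_m-J_r^l)E_m^l,$$

and the right side is independent of $a_l$. So the induction hypothesis applies to $E_j^r$.

Finally, $E_j=(\rho_j-J_r)^{-1}E_j^r$. As $a_r$ varies, $E_j^r$ stays fixed, while by (i) the line $\mathbb RE_r$ takes every direction. When this line is parallel to $E_j^r$, we have $|E_j|=|E_j^r|/|\rho_j-\rho_r|$. When it is perpendicular, $|E_j|=|E_j^r|/(\rho_j+\rho_r)$. This gives the remaining factor. ∎

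### Proof of Proposition 4.1

(a) Integrate (4.2) over $\mathbb T$, and apply Lemma 2.2(a) to each $v(a)$. With the other coordinates of $a$ fixed, we obtain

$$\int_0^{2\pi}\|e_j(a)\|_4^4\,da_j\le C\rho_1^8\delta^{-4}.$$

Hence $\mathbb E_a\|e_j(a)\|_4^2\le C\rho_1^4\delta^{-2}\varepsilon^{-1/2}$. Now apply Lemma 2.1(a).

(b) Fix $x\in\mathbb T$. By (4.2), $\sup_a|e_j(a,x)|\cdot\inf_a|e_j(a,x)|=1$. Lemma 4.2 therefore gives

$$\sup_a|e_j(a,x)|^2\ge\Lambda.$$

Let $p=k+2$. Apply Morrey's inequality in $a\in[0,2\pi]^{k+1}$ and integrate in $x$. Using (4.3), we get

$$\Lambda^{p/2}\le C\max_a\big(\|e_j(a)\|_p^p+\|\nabla_ae_j(a)\|_p^p\big)\le C\max_{a,\;r\in W}\|e_r(a)\|_{3p}^{3p}.$$

Suppose that $\omega_n(v(a))<c_k\rho_{j+k}$ for all $a$. If $c_k$ is small, Lemma 2.1(b) gives $\|e_r(a)\|_{3p}\le2\sqrt n$. Hence $\Lambda\le Cn^3$, with $C$ depending only on $k$. For small $c_k$ this contradicts $n<c_k\Lambda^{1/3}$. ∎

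## 5. Level spacing

Given $A>0$, let $\mathcal G_N$ be the set of $u\in C^\alpha_+$ such that

$$[u]_\alpha\le N^{\alpha/2},\qquad\rho_N\ge N^{-s},\qquad\operatorname{dist}(\rho_j^2,\operatorname{spec}K^2)\ge N^{-A}\quad(j\le N).$$

**Proposition 5.1.** *For every $q\ge1$ there is $A$ such that $\mu(\mathcal G_N^c)\le N^{-q}$ for all large $N$.*

*Proof.* In this proof the constants $C$ do not depend on $A$.

**Step 1: the first two conditions.** By Fernique's theorem, $[u]_\gamma$ has Gaussian tails for each $0<\gamma<s-\frac12$. This handles the first condition.

Let $M=\lceil N^{1+1/(2s)}\rceil$ and $\Gamma=(\hat u(M+j+l))_{0\le j,l<M}$. Outside an event of probability smaller than any power of $1/N$,

$$\|\Gamma\|_{HS}^2\ge cM^{2-2s},\qquad\|\Gamma\|^2\le\omega_M(u)^2\le M^{1-2s}N^{1/(4s)}.$$

The first bound is a lower tail estimate for $\sum_{3M/2\le m<2M}|\xi_m|^2$. The second is Fernique's theorem with $\gamma$ close to $s-\frac12$.

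Since $\Gamma$ is a submatrix of the matrix of $H$, we have $\|\Gamma\|_{HS}^2\le N\|\Gamma\|^2+M\rho_N^2$. Thus $\rho_N^2\ge\frac c2M^{1-2s}\ge N^{-2s}$.

From now on we assume the first two conditions. Then $H$ and $K$ each have at most $L=N^C$ singular values above $N^{-s}/2$. By Lemma 2.1(b), the corresponding eigenvectors have $C^{\alpha/2}$ norm at most $N^C$. Put $\eta=N^{-A/6}$.

**Step 2: close singular values have nearly disjoint eigenvectors.** We show that, outside an event of probability $CN^{-q-1}$,

$$j\ne l,\quad\rho_j,\rho_l\ge N^{-s}/2,\quad|\rho_j-\rho_l|\le\eta^2\quad\Longrightarrow\quad\|e_je_l\|_2\le N^C\eta^\beta.\tag{5.1}$$

The convex function $\mathcal K_j(u)=\rho_1+\dots+\rho_j$ is the maximum of $\sum_{m\le j}\operatorname{Re}\langle u,f_m^2\rangle$ over orthonormal families $f_1,\dots,f_j$. Put

$$Z_{j,h}=\mathcal K_j(u+h)+\mathcal K_j(u-h)-2\mathcal K_j(u)\ge0.$$

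For $l>j$, test $\mathcal K_j(u\pm h)$ on $e_1,\dots,e_{j-1},(e_j\pm e_l)/\sqrt2$. Do the same with $e_l$ replaced by $-e_l$. This gives

$$2|\operatorname{Re}\langle h,e_je_l\rangle|\le\rho_j-\rho_l+Z_{j,h}.\tag{5.2}$$

Let $\mathcal D_\pm$ be the Cameron–Martin densities for the shifts by $\pm h$. Then $\mathbb E(\mathcal D_++\mathcal D_--2)^2=4\cosh(2\|h\|_{H^s}^2)-4$. Also $\mathcal K_j\le j\|u\|_\infty$. So for $\|h\|_{H^s}\le1$,

$$\mathbb EZ_{j,h}=\mathbb E\big[\mathcal K_j\,(\mathcal D_++\mathcal D_--2)\big]\le Cj\|h\|_{H^s}^2.$$

Let $D=\lceil\eta^{-1/(4s+4)}\rceil$. Sum $Z_{j,h}$ over $j\le L$ and over $h\in\{\eta z^m,i\eta z^m:0\le m<D\}$. By Markov's inequality, the sum is at most $N^CD^{2s+1}\eta^2$ outside an event of probability $CN^{-q-1}$.

In that case, for $j,l$ as in (5.1), inequality (5.2) gives $|\widehat{e_je_l}(m)|\le N^CD^{2s+1}\eta$ for $m<D$. The Hölder bound controls the remaining frequencies, so

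$$\|e_je_l\|_2\le N^C\big(D^{2s+2}\eta+D^{-\alpha/2}\big)\le N^C\eta^\beta.$$

This is (5.1). The same argument applied to $S^*u$ proves (5.1) for the eigenvectors of $K$.

**Step 3: a small gap contradicts (5.1).** Suppose that the third condition fails. Then there are unit vectors with $He=\rho e$ and $Kf=\rho'f$, where $\rho\ge N^{-s}$ and $|\rho^2-\rho'^2|<\eta^6$. By (2.1),

$$(\rho^2-\rho'^2)\langle e,f\rangle=\langle e,u\rangle\langle u,f\rangle.$$

So one of the two factors on the right has modulus at most $\eta^3$.

* If $|\langle u,f\rangle|\le\eta^3$, put $\mathcal H=H$ and $\varphi=f$. By (2.1), $(H^2-\rho'^2)f=\langle f,u\rangle u$, and $(H^2-\rho'^2)(zf)$ is the constant $\rho'\langle u,f\rangle$.
* If $|\langle e,u\rangle|\le\eta^3$, put $\mathcal H=K$ and $\varphi=S^*e=Ke/\rho$. Here $(K^2-\rho^2)e=-\langle e,u\rangle u$. Also $z\varphi=e-\langle e,1\rangle$, with $|\langle e,1\rangle|\le\eta^3/\rho$.

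In both cases $\frac12\le\|\varphi\|_2\le1$ and

$$\|(\mathcal H^2-\rho^2)\varphi\|_2+\|(\mathcal H^2-\rho^2)(z\varphi)\|_2\le N^C\eta^3.$$

Let $(\psi_l)$ be the orthonormal eigenvectors of $\mathcal H$ with singular values within $\eta^2/2$ of $\rho$. There are at most $L$ of them. Up to $L^2$ errors of size $N^C\eta$, we have $\varphi=\sum p_l\psi_l$ and $z\varphi=\sum p_l'\psi_l$, with $|p_l|,|p'_l|\le1$. Hence

$$\Big\|\sum_l(p_lz-p_l')\psi_l\Big\|_2\le N^C\eta.$$

Choose $j$ with $|p_j|\ge N^{-C}$, multiply by $\psi_j$, and use (5.1). We find

$$\|(p_jz-p_j')\psi_j^2\|_2\le N^C\eta^\beta.$$

On the other hand, the Hölder bound shows that $|\psi_j|\ge\frac12$ on an arc of length $N^{-C}$. On at least half of this arc, $|p_jz-p_j'|\ge N^{-C}$. So the left side is at least $N^{-C}$. This is a contradiction when $A$ is large. ∎

From now on $A$ is determined by $q$, and constants may depend on both.

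## 6. Resampling the angles

**Proposition 6.1.** *Let $0<\varepsilon\le1$, and let $b$ be a random vector in $[-\varepsilon,\varepsilon]^N$. For each of (X) and (Y) below, there are random functions $u,\tilde u$ with the following properties.*

* *$u$ has law $\mu$ and is independent of $b$.*
* *The law of $\tilde u$ is within total variation distance $N^C\varepsilon^\beta$ of $\mu$.*
* *Outside an event of probability $3N^{-q}$, we have $u\in\mathcal G_N$, and the chosen estimate holds for all $t\in\mathbb R$ and $n\ge1$:*

$$|\omega_n(\Phi_t\tilde u)-\Omega_n(u;t,b)|\le nN^C(\varepsilon+|t|\varepsilon^{1+\beta}),\tag{X}$$

$$|\omega_n(\Phi_t\tilde u)-\Omega_n(u;t,tb)|\le nN^C(\varepsilon+|t|\varepsilon^{1+\beta}).\tag{Y}$$

*Proof.* For $u\in\mathcal G_N$ and $j\le N$, define

$$X_j=-i\rho_je_j^2,\qquad Y_j=ie_jg_j.$$

Neither depends on the sign of $e_j$. We shall see that $X_j$ changes the $j$th angle and $Y_j$ changes its frequency $\rho_j^2$. Let $h(u)=\sum b_jX_j$ in case (X) and $h(u)=\sum b_jY_j$ in case (Y). Set $h=0$ outside $\mathcal G_N$.

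For $u,u'\in\mathcal G_N$,

$$\|h(u)\|_{C^{\alpha/2}}\le N^C\varepsilon,\qquad\|h(u)-h(u')\|_1\le N^C\varepsilon\|u-u'\|_\infty.\tag{6.1}$$

The first bound follows from (2.5) and Lemma 2.1(b). It implies the second unless $\|u-u'\|_\infty$ is smaller than a large negative power of $N$. In that case we use perturbation theory for the simple eigenvalue $\rho_j$ of the real symmetric operator $H_u$, which is isolated by $N^{-C}$. The eigenvalue, the suitably signed eigenvector and the reduced resolvent all change by at most $N^C\|u-u'\|_\infty$. By (2.4), so does $g_j$ in $L^2$. This proves (6.1).

Below, $O(\varepsilon^m)$ denotes an operator of norm at most $N^C\varepsilon^m$.

**Step 1: case (X).** Let $G=-i\sum b_jB_{e_j}$. It is skew-adjoint and $O(\varepsilon)$. Lemma 2.2(b) gives

$$H_h=[G,H]+iP_bH,\qquad K_h=[G,K],\qquad[S^*,G]=-iS^*P_b.$$

The term $iP_bH$ anticommutes with $H$. Consequently

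$$\mathrm e^{-G}H_{u+h}^2\mathrm e^G=H^2+O(\varepsilon^2),\qquad\mathrm e^{-G}K_{u+h}^2\mathrm e^G=K^2+O(\varepsilon^2),$$

$$\mathrm e^{-G}S^*\mathrm e^G=S^*\mathrm e^{-iP_b}+O(\varepsilon^2),\qquad\mathrm e^{-G}H_{u+h}\mathrm e^G=H+O(\varepsilon).$$

It follows that

$$|\Omega_n(u+h;t,0)-\Omega_n(u;t,b)|\le nN^C(\varepsilon+|t|\varepsilon^2).\tag{6.2}$$

**Step 2: case (Y).** Consider one index and drop it from the notation. With $G=iB_g/\rho$, Lemma 2.2(b) gives

$$K_Y=[G,K],\qquad H_Y=[G,H]+\mathcal L,\qquad\mathcal Lf=-i\rho^{-1}\langle Hg,f\rangle e.$$

Since $H(Hg-\rho g)=\bar\kappa u$,

$$(H\mathcal L+\mathcal LH)f=-i\rho^{-1}\langle f,H^2g-\rho Hg\rangle e=\frac{\langle f,u\rangle}{\langle e,u\rangle}\,e.$$

This operator equals $P+[G',H^2]$, where

$$G'f=\frac{\langle f,(H^2-\rho^2)^{-1}(I-P)u\rangle}{\langle e,u\rangle}\,e,\qquad\|G'\|\le N^C.$$

Summing over the indices, we obtain linear operators $G_1,G_2=O(\varepsilon)$ such that

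$$H_{u+h}^2=H^2+P_b+[G_1,H^2+P_b]+O(\varepsilon^2),\qquad K_{u+h}^2=K^2+[G_2,K^2]+O(\varepsilon^2).$$

Both relations have the form $M'=M+[G,M]+O(\varepsilon^2)$, with $M,M'$ selfadjoint and $G=O(\varepsilon)$. Such a relation implies $M'(I+G)-(I+G)M=O(\varepsilon^2)$. Duhamel's formula then gives

$$\|\mathrm e^{itM'}-\mathrm e^{itM}\|\le N^C(\varepsilon+|t|\varepsilon^2).$$

So (6.2) holds in case (Y) with $tb$ in place of $b$.

**Step 3: the shift.** Let $u',u''$ have law $\mu$, with $u',u'',b$ independent. Let $D=\lceil\varepsilon^{-1/(4s+4)}\rceil$, and let $\pi_D$ be the Fejér mean with frequencies below $D$. Put

$$u=\sqrt{1-\varepsilon}\,u'+\sqrt\varepsilon\,u'',\qquad\tilde u=u+\pi_Dh(u').$$

Given $u'$ and $b$, the passage from $u$ to $\tilde u$ is a deterministic shift of $u''$. Its Cameron–Martin norm is at most $N^CD^s\varepsilon^{1/2}\le N^C\varepsilon^{1/4}$. This gives the total variation bound.

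Outside an event of probability $3N^{-q}$, all of $u,u',u''$ lie in $\mathcal G_N$. Then $\|u-u'\|_\infty\le N\sqrt\varepsilon$, and (6.1) gives

$$\|\tilde u-u-h(u)\|_\infty\le D\|h(u')-h(u)\|_1+\|\pi_Dh(u)-h(u)\|_\infty\le N^C\varepsilon\big(D\sqrt\varepsilon+D^{-\alpha/2}\big).$$

This is at most $N^C\varepsilon^{1+\beta}$. Combining it with (3.4), Lemma 3.1 and Steps 1–2 proves the proposition. ∎

## 7. Upper bounds

**Proposition 7.1.** *There is an integer $\nu\ge1$ such that, for all large $N$,*

$$\sup_{t\in\mathbb R}\ \mu\big\{\omega_{N^\nu}(u(t))>3N^{-\alpha/2}\big\}\le CN^{-3}.$$

*Proof.* Take $q=3$ and $\lambda=N^{-\alpha/2}$. On $\mathcal G_N$ we have $\rho_{N+1}\le\lambda$. Let $a$ be uniform in $[0,\varepsilon]^N$ with $\varepsilon\le2\pi$. For $u\in\mathcal G_N$, Proposition 4.1(a) and Markov's inequality give

$$\mathbb P_a\{\Omega_n(u;t,a)>2\lambda\}\le N^C(n\varepsilon)^{-1/2}.\tag{7.1}$$

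*Long times.* Let $a$ be uniform in $[0,2\pi]^N$. Choose $n$, a fixed power of $N$, so that (7.1) is at most $N^{-3}$. Apply (Y) with $b=a/t$. The error in (Y) and the total variation error are both at most $nN^C|t|^{-\beta}$. For a suitable constant $m$, this is at most $N^{-3}$ whenever $|t|\ge N^m$. For these times, $\mu\{\omega_n(u(t))>3\lambda\}\le CN^{-3}$.

*Times $|t|\le N^m$.* Let $b$ be uniform in $[0,\varepsilon]^N$, and put $n=\lceil\varepsilon^{-1-\beta/2}\rceil$. Then (7.1) is at most $N^C\varepsilon^{\beta/4}$. The error in (X) and the total variation error are at most $N^{C+m}\varepsilon^{\beta/2}$. Taking $\varepsilon$ to be a sufficiently large negative power of $N$ makes all three at most $N^{-3}$.

Since $\omega_n$ is nonincreasing in $n$, one exponent $\nu$ serves in both cases. ∎

### Proof of Theorem 2(a) and the upper bound in 2(b)

Put $\gamma_0=\alpha/(2\nu)$. Fix $t$ and a large dyadic $N_0$. Outside an event of probability $CN_0^{-3}$, we have $\rho_1\le N_0^{1/2}$ and

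$$\omega_{N^\nu}(u(t))\le3N^{-\alpha/2}\qquad\text{for all dyadic }N\ge N_0.$$

Using $\omega_n\le\rho_1$ for $n\le N_0^\nu$, we deduce that $[u(t)]_{\gamma_0}\le CN_0$. Thus $\mu\{[u(t)]_{\gamma_0}>R\}\le CR^{-3}$, uniformly in $t$. This proves (a).

If $s>1$, choose $\frac12<\gamma<s-\frac12$ and $1/\gamma<p<2$. By (2.2), for $n\ge0$,

$$\sum_{m\ge2n}m|\hat u(t,m)|^2\le2\,\omega_n(u(t))^{2-p}\sum_j\rho_j^p\le C(1+n)^{-\gamma_0(2-p)}[u(t)]_{\gamma_0}^{2-p}[u_0]_\gamma^p.$$

Hölder's inequality and (a) give $\mathcal E(t,n)\le Cn^{-c}$. ∎

### Proof of the upper bound in Theorem 1

Apply Proposition 7.1, a union bound and the Borel–Cantelli lemma. Almost surely, for all large dyadic $N$,

$$\omega_{N^\nu}(u(t))\le3N^{-\alpha/2}\qquad\text{for all }t\in N^{-1}\mathbb Z\cap[-N,N].$$

Let $2N^\nu\le M<2(2N)^\nu$. The equation, Bernstein's inequality and (2.3) give

$$\|\partial_t\Delta_Mu\|_\infty\le CM^{1/(2\nu)}\|u\|_{6\nu}^3\le CN^{1/2}\rho_1^3.$$

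By (2.3) again, $\|\Delta_Mu(t)\|_\infty\le C(u_0)M^{-\gamma_0}$ for all $|t|\le N$. For a given $t$, this covers all $M\ge C(u_0)(1+|t|)^\nu$. For smaller $M$ we use $\|\Delta_Mu\|_\infty\le C\rho_1$. Hence, almost surely,

$$[u(t)]_{\gamma_0}\le C(u_0)(1+|t|)\qquad\text{for all }t.\tag{7.2}$$

It remains to raise the regularity. Write $u=v+w$, where $v$ is a smooth truncation of $u$ to frequencies at most $M/8$. Then

$$|u|^2u=v^2\bar u+2|v|^2w+2v|w|^2+w^2\bar u.$$

We have $\Delta_M(v^2\bar u)=0$ and $\Delta_Mw=\Delta_Mu$. Also $\|w\|_\infty\le CM^{-\gamma}[u]_\gamma$ for every $\gamma>0$. The kernel of $\Delta_M$ gives the commutator bound

$$\big\|[\Delta_M,|v|^2]w\big\|_\infty\le CM^{-\gamma_0}[u]_{\gamma_0}^2\|w\|_\infty.$$

Therefore

$$\big\|i\partial_t\Delta_Mu-2|v|^2\Delta_Mu\big\|_\infty\le CM^{-\gamma-\gamma_0}[u]_{\gamma_0}^2[u]_\gamma.$$

The real potential $2|v|^2$ does not change $|\Delta_Mu|$. So, for $t\ge0$ and $0<\gamma'\le\gamma+\gamma_0$,

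$$[u(t)]_{\gamma'}\le C[u_0]_{\gamma'}+C\int_0^t[u(t')]_{\gamma_0}^2[u(t')]_\gamma\,dt'.$$

Starting from (7.2), finitely many iterations give a polynomial bound in each $C^\gamma$ with $\gamma<s-\frac12$. The exponent is deterministic. The Sobolev bound follows from $C^\gamma\subset H^\sigma$ for $\sigma<\gamma$. ∎

## 8. Lower bounds

Fix $k\ge1$ and $q\ge1$. On $\mathcal G_N$,

$$\sum_{j\le N-k}\log\frac{\rho_j}{\rho_{j+k}}\le k\log\frac{\rho_1}{\rho_N}\le C\log N.$$

By averaging over $j$ and Markov's inequality, there is a deterministic index $j=j(N)\le N-k$ for which

$$\mathcal G_N'=\big\{u\in\mathcal G_N:\log(\rho_j/\rho_{j+k})\le N^{-4/5}\big\}$$

has measure at least $1-N^{-1/6}$. Let $W=\{j,\dots,j+k\}$, and regard vectors in $\mathbb R^W$ as vectors in $\mathbb R^N$.

On $\mathcal G'_N$ we have $\Lambda\ge N^{4k/5}$, $\rho_{j+k}\ge N^{-s}$ and $\rho_j\le2\rho_{j+k}$. So Proposition 4.1(b) applies to every $n\le N^{k/4}$. Together with (3.3), it gives a constant $c_*=c_*(k)>0$ with the following property.

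**(∗)** *Let $u\in\mathcal G_N'$, $t\in\mathbb R$ and $1\le n\le N^{k/4}$. Put $\ell=c_*/n$. There is a cube $Q(u,t)\subset\mathbb T^W$ of side $2\pi\ell$ on which $\Omega_n(u;t,\cdot)\ge2c_*N^{-s}$.*

In both proofs below, $a$ is uniform in $[0,2\pi]^W$.

### Proof of the lower bound in Theorem 2(b)

Take $k=\lceil\sqrt{8s}\rceil$ and $q=k(k+1)$. Given a large $n$, let $N=\lceil n^{4/k}\rceil$. Apply (Y) with $b=a/t$, and use (∗). If $|t|\ge n^{C'}$ with $C'$ large, the error in (Y) is at most $c_*N^{-s}$, and

$$\mu\{\omega_n(u(t))\ge c_*N^{-s}\}\ge\tfrac12\ell^{k+1}-3N^{-q}-N^C|t|^{-\beta}\ge\tfrac14\ell^{k+1}.$$

By (2.2),

$$\mathcal E(t,n)\ge\mathbb E\,\omega_n(u(t))^2\ge c\,n^{-k-1-8s/k}.$$

Finally, $k+1+8s/k\le2\sqrt{8s}+2<6\sqrt s+2$. ∎

### Proof of the lower bound in Theorem 1

Since $H^\sigma\subset C^{\sigma-1/2}$, it suffices to treat $\mathcal X=C^\gamma$. Choose $k$ with $k\gamma/4>s+1$, and take $q=1$. Put

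$$n=\lfloor N^{k/4}\rfloor,\qquad p=\ell^{k+1},\qquad J=\lceil N/p\rceil,\qquad I=\{J^2+1,\dots,J^2+J\}.$$

Let $\tau=N^{C'}$, where $C'$ is a large integer to be chosen. We examine the solution at the times $m\tau$ with $m\in I$.

Fix $u\in\mathcal G_N'$. Let $Z$ be the number of $m\in I$ such that $ma\in Q(u,m\tau)$ modulo $2\pi$. Then $\mathbb E_aZ=Jp\ge N$.

Let $m\ne m'$ belong to $I$. Given $ma_r$ modulo $2\pi$, the variable $m'a_r$ is uniform on a coset of the subgroup of $\mathbb T$ of order $m/\gcd(m,m')$. This order is at least $J$, because $\gcd(m,m')\le|m-m'|<J$. So the probability that both $m$ and $m'$ are counted is at most

$$\ell^{k+1}(\ell+1/J)^{k+1}\le p^2(1+1/N)^{k+1}.$$

Chebyshev's inequality gives $\mathbb P_a\{Z=0\}\le C/N$. Thus, with probability at least $1-C/N$ in $a$,

$$\max_{m\in I}\Omega_n(u;m\tau,ma)\ge2c_*N^{-s}.$$

Now apply (Y) with $b=a/\tau$. At all the times $m\tau$, the error in (Y) and the total variation error are at most $nJ^2N^C\tau^{-\beta}$. Choose $C'$ so that this is at most $N^{-s-1}$. We obtain

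$$\mu\Big\{\max_{m\in I}\omega_n(u(m\tau))<c_*N^{-s}\Big\}\le2N^{-1/6}.$$

All these times lie in $[0,N^{C''}]$ for a constant $C''$, and the probabilities are summable over dyadic $N$. By the Borel–Cantelli lemma, almost surely

$$\sup_{0\le t\le N^{C''}}[u(t)]_\gamma\ge c_*N^{k\gamma/4-s}\ge N$$

for all large dyadic $N$. Given a large $T$, choose a dyadic $N$ with $N^{C''}\le T<(2N)^{C''}$. The lower bound follows, with any exponent $c<1/C''$. ∎
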